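\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title{Smoothings of compact K\"ahler spaces are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
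We prove that every small smoothing of a compact K\"ahler space is a K\"ahler manifold, with no hypothesis on the singularities. We also prove that every small deformation of such a space lies in Fujiki's class $\cC$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli theory of K\"ahler manifolds begins with the theorem of Kodaira and Spencer that a small deformation of a compact K\"ahler manifold is again K\"ahler \cite{KS}. Many of the families that arise in practice have singular members, and smoothing a singular space is one of the main ways of constructing compact complex manifolds. One would therefore like to know what becomes of the theorem when the central fibre is singular.

The direct generalisation is false, as was shown by Moishezon \cite{Mo}. Bingener proved that it does hold for flat deformations of a K\"ahler space $X_0$ for which the map
\begin{equation}\label{eq:bingener}
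H^2(X_0,\R)\to H^2(X_0,\O_{X_0})
\end{equation}
is surjective \cite{Bi}, and Namikawa checked this condition for rational singularities \cite{Na1}. This leaves the question of whether a \emph{smoothing} of an arbitrary K\"ahler space is K\"ahler. To our knowledge the question has been open even when $X_0$ is projective, the difficulty being that an ample line bundle need not deform. Our main result answers it. Recall that a compact complex space is in \emph{Fujiki's class} $\cC$ if it is the holomorphic image of a compact K\"ahler manifold.

\begin{theorem}\label{mainthm}
Let $\pi:\X\to S$ be a proper holomorphic map of complex spaces, and suppose that the reduced fibre $X_0$ over a point $0\in S$ is K\"ahler. Then $0$ has a neighbourhood over which
\begin{enumerate}[(i)]
\item every fibre is in class $\cC$;
\item every fibre which is smooth, or is normal with rational singularities, is K\"ahler.
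\end{enumerate}
\end{theorem}

The base may have any dimension, and $\pi$ is not assumed to be flat. Example \ref{example} shows that the fibres in $(i)$ need not be K\"ahler, even when $X_0$ is a product of two nodal cubics.

A K\"ahler Moishezon space with rational singularities is projective \cite{Na2}, so the following is an immediate consequence.

\begin{corollary}\label{cor:kuranishi}
Let $X_0$ be a complex projective scheme. Over a sufficiently small neighbourhood of the origin in its Kuranishi space,
\begin{enumerate}[(i)]
\item every smooth fibre is K\"ahler;
\item every Moishezon fibre with rational singularities is projective.
\end{enumerate}
\end{corollary}

\noindent For a family over a disc which is bimeromorphic to a projective family, the conclusion of $(ii)$ is due to Koll\'ar \cite{Ko}.

Since the K\"ahler condition is not open for singular spaces, it is natural to look for an open condition lying behind Theorem \ref{mainthm}. Membership of class $\cC$ is not open either, even for manifolds, by examples of Campana and LeBrun--Poon \cite{Ca,LP}. We show that it becomes open in the presence of a symplectic form. Call a proper map \emph{tamed} if, locally on the base, its total space carries a closed real two-form which is positive on all complex tangent lines. We shall see that a proper map is tamed near any K\"ahler fibre.

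\begin{theorem}\label{thm:tamed}
Let $\pi:\X\to S$ be a tamed proper holomorphic map. Then the set of $s\in S$ for which $X_s$ is in class $\cC$ is open. If $\pi$ is flat, this set is also closed.
\end{theorem}

Most of the work lies in the case of a semistable family over a disc. There the only hypothesis needed is cohomological.

\begin{theorem}\label{thm:semistable}
Let $Y\to\Delta$ be a semistable family with central fibre $\bigcup_a D_a$. Suppose that each component $D_a$ has a K\"ahler class $\kappa_a$, and that $\kappa_a$ and $\kappa_b$ have the same restriction to $D_a\cap D_b$ for all $a,b$. Then $Y_t$ is K\"ahler for all sufficiently small $t\neq0$.
\end{theorem}

Even for projective central fibres, this does not follow from Bingener's theorem. For the union of the four coordinate planes in $\pr^3$, the image of \eqref{eq:bingener} is a real line in $\C$. The defect comes from the second cohomology of the dual complex. Because of it, we correct the K\"ahler class using classes on $Y_t$ which need not extend over the central fibre.

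We prove Theorem \ref{thm:semistable} by gluing. As $t\to0$, the fibre $Y_t$ develops necks whose length is of order $L=-\log|t|^2$. We interpolate between K\"ahler metrics on the $D_a$ along these necks. There is an obstruction to doing so in the second cohomology of the dual complex, which we remove using the Hodge index theorem. The result is a Hermitian metric whose exterior derivative is smaller than any power of $L^{-1}$. We then show that the $\db$-equation on $Y_t$ can be solved with a loss of only a fixed power of $L$, and this allows us to correct the metric to a K\"ahler one. To pass from discs to arbitrary bases, we show that the K\"ahler condition is closed in tamed smooth families.

\subsection*{Relation to other work}
The Hodge theory of semistable families is due to Steenbrink \cite{St}, and we use his degeneration theorem. The role of compatible K\"ahler classes in that theory goes back to Deligne, Saito and Guill\'en--Navarro Aznar \cite{GN}, and our Lemma \ref{lem:index} is an elementary case of their positivity argument. Friedman has used limiting mixed Hodge structures to prove the $\partial\db$-lemma for certain smoothings \cite{Fr}. These results concern the cohomology of the nearby fibres, and do not produce metrics. Interpolation along the necks is familiar from the study of projective degenerations, for example in work of Tian and Y.~Li \cite{Ti,YLi}. For a recent openness result in the case of isolated singularities, see Imagi \cite{Im}.

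Manifolds carrying a taming form are called Hermitian-symplectic, and Streets--Tian have asked whether the compact ones are always K\"ahler \cite{ST}. Chiose proved that those in class $\cC$ are \cite{Ch1}, and we use his theorem repeatedly. Our closedness argument rests on a Monge--Amp\`ere estimate of Chiose and Popovici \cite{Ch2,Po}. Limits of K\"ahler manifolds in smooth families have been studied, without a taming hypothesis, by Li--Liu and M.-L.~Li \cite{LL,Li}. We do not use their results. The main new content here is the openness at singular fibres.

\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelim} collects what we need about taming forms, the class $\cC$ and semistable families. Section \ref{sec:construction} contains the gluing construction, and proves Theorem \ref{thm:semistable}. Theorems \ref{thm:tamed} and \ref{mainthm} are deduced in Section \ref{sec:general}.

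\vspace{4mm}\noindent{\bf Notation:} Complex spaces are Hausdorff and second countable, and manifolds need not be connected. Apart from flatness, every property we discuss refers to the underlying reduced spaces. We write $d^c=i(\db-\partial)$.

A smooth form on a complex space is given, in a local embedding, by a smooth form on the ambient space, taken modulo the differential ideal generated by the holomorphic equations and their conjugates. Such forms can be pulled back by holomorphic maps and evaluated on Zariski tangent vectors. A real two-form $\Omega$ is \emph{positive} if $\Omega(v,Jv)>0$ for every nonzero Zariski tangent vector $v$; it need not have type $(1,1)$. A space is \emph{K\"ahler} if it has an open cover carrying smooth real functions $\varphi_j$ such that each $dd^c\varphi_j$ is positive and each difference $\varphi_j-\varphi_k$ is locally the real part of a holomorphic function \cite{Va}.

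\section{Preliminaries}\label{sec:prelim}

\subsection{Taming forms}

\begin{definition}
A \emph{taming form} is a closed positive real two-form. A proper map $\pi:\X\to S$ is \emph{tamed} if every point of $S$ has a neighbourhood whose preimage carries a taming form.
\end{definition}

We use the following consequence of the compactness of the set of unit tangent vectors over a compact set $K$.

\begin{enumerate}
\item[$(*)$] Let $\Omega,\Theta$ be real two-forms. Suppose that for all nonzero tangent vectors $v$ at points of $K$ we have $\Theta(v,Jv)\geq0$, and that $\Omega(v,Jv)>0$ whenever $\Theta(v,Jv)=0$. Then $\Omega+C\Theta$ is positive near $K$ for $C\gg0$.
\end{enumerate}

\begin{lemma}\label{lem:extend}
Let $X$ be a compact K\"ahler subspace of a complex space $\X$. Then some neighbourhood of $X$ carries a taming form.
\end{lemma}

\begin{proof}
Extend the local potentials of $X$ to smooth functions $\varphi_j$ on finitely many open sets $U_j\subset\X$. After refining the cover, there are holomorphic functions $h_{jk}=-h_{kj}$ on $U_j\cap U_k$ such that
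$$r_{jk}=\varphi_k-\varphi_j+\Rea h_{jk}$$
vanishes at every point of $X$. The function $h_{jk}+h_{kl}+h_{lj}$ has zero real part on $X$, so it is locally constant there. After shrinking the cover we may therefore write it as $ic_{jkl}+e_{jkl}$, where $c$ is a locally constant real cocycle and $e$ is a holomorphic cocycle vanishing on $X$.

Take a partition of unity $\rho_j$ near $X$ consisting of squares of smooth functions, and set
$$\psi_j=\varphi_j+\sum_l\rho_lr_{jl},\qquad a_{jk}=\sum_m\rho_me_{jkm},\qquad b_j=\sum_{l,m}\rho_le_{jlm}\db\rho_m.$$
The cocycle identities give $\psi_j-\psi_k=\Rea(h_{jk}-a_{jk})$ and $b_j-b_k=\db a_{jk}$. Any complex function $u$ satisfies $d^c\Rea u=d\Ima u+2\Rea(i\db u)$. Hence the one-forms $\theta_j=d^c\psi_j+2\Rea(ib_j)$ satisfy
$$\theta_j-\theta_k=d\Ima(h_{jk}-a_{jk}),$$
and $\Omega=d\theta_j$ is a well-defined closed real two-form near $X$.

We may assume that the ideal of $X$ in $U_j$ is generated by a tuple $f_j$ of holomorphic functions. Put
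$$\Theta=dd^c\Big(\sum_j\rho_j|f_j|^2+\sum_{j,l}\rho_j\rho_lr_{jl}^2\Big).$$
Let $v\neq0$ be tangent to $\X$ at $x\in X$, and choose $j$ with $\rho_j(x)>0$. Then $\Theta(v,Jv)\geq0$. If equality holds, then $v$ is tangent to $X$, and $dr_{jl}$ kills $v$ and $Jv$ for every $l$ with $\rho_l(x)>0$. For the remaining $l$ we have $d\rho_l(x)=0$. Moreover $db_j(v,Jv)=0$, because $e$ lies in the ideal of $X$. Thus
$$\Omega(v,Jv)=\sum_l\rho_l(x)\,dd^c\varphi_l(v,Jv)>0,$$
and we conclude by $(*)$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $\X\to S$ be tamed. Then so is its base change by a holomorphic map $\Delta\to S$ from a disc. So also is the composition $Y\to\X\to S$, whenever $f:Y\to\X$ is projective locally over $S$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a taming form. The base change is a subspace of $\X\times\Delta$, on which $\Omega+dd^c|t|^2$ is a taming form. For the second claim, a relatively ample line bundle has, near a given fibre, a Hermitian metric whose curvature $\Theta$ is positive on the kernel of $df$. By $(*)$, the form $f^*\Omega+\epsilon\Theta$ is positive near that fibre for small $\epsilon>0$.
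\end{proof}

\subsection{The class $\cC$}
The class $\cC$ is preserved under taking closed subspaces, finite unions and holomorphic images. It also contains any space admitting a projective morphism to one of its members \cite{Fu}. A compact manifold lies in $\cC$ if and only if it carries a \emph{K\"ahler current}, that is, a closed $(1,1)$-current which dominates a Hermitian metric \cite{DP,Va}.

On a manifold, the $(1,1)$-part of a taming form is a $\partial\db$-closed Hermitian metric. The following theorem therefore applies to every manifold in class $\cC$ which carries a taming form.

\begin{theorem}[Chiose \cite{Ch1}]\label{thm:chiose}
A compact manifold in class $\cC$ which admits a $\partial\db$-closed Hermitian metric is K\"ahler.
\end{theorem}

We also need to identify a particular K\"ahler class. The following argument is of the same kind as Chiose's.

\begin{lemma}\label{lem:class}
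If $\Omega$ is a taming form on a compact K\"ahler manifold, then the Hodge component $[\Omega]^{1,1}$ is a K\"ahler class.
\end{lemma}

\begin{proof}
Choose a K\"ahler form $\kappa$ with $\Omega^{1,1}\geq\kappa$. Let $r$ be the infimum of the $r'\geq0$ for which $[\Omega]^{1,1}+r'[\kappa]$ is K\"ahler, and consider the nef class $\alpha=[\Omega]^{1,1}+r[\kappa]$. For a subvariety $V$ of dimension $p>0$ and K\"ahler classes $\alpha_2,\dots,\alpha_p$, consideration of types gives
$$\alpha\cdot\alpha_2\cdots\alpha_p\cdot V\geq[\Omega]\cdot\alpha_2\cdots\alpha_p\cdot V\geq[\kappa]\cdot\alpha_2\cdots\alpha_p\cdot V.$$
By continuity the same holds for nef classes $\alpha_j$. Applying this $p$ times gives $\alpha^p\cdot V\geq[\kappa]^p\cdot V>0$. A nef class with this property for all $V$ is K\"ahler, by Demailly--P\u{a}un \cite{DP}. As the K\"ahler cone is open, $r=0$.
\end{proof}

\subsection{Semistable families}
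A \emph{semistable family} is a proper holomorphic map $\pi:Y\to\Delta$ from a manifold to a disc which is a submersion over $\Delta^*$, and whose fibre over $0$ is a reduced simple normal crossings divisor.

\begin{theorem}[Hironaka, Kempf--Knudsen--Mumford--Saint-Donat \cite{KKMS}]\label{thm:reduction}
Let $X\to\Delta$ be proper, and suppose that every irreducible component of $X$ dominates $\Delta$. After shrinking $\Delta$ and making a base change $t\mapsto t^m$, there is a semistable family $Y\to\Delta$ with a surjective projective morphism $Y\to X$ over $\Delta$. If $X$ is smooth over $\Delta^*$, this morphism can be taken to be an isomorphism over $\Delta^*$.
\end{theorem}

For a semistable family we write $\Lambda^p=\Omega^p_{Y/\Delta}(\log Y_0)$. This is a holomorphic vector bundle on $Y$, whose restriction to a smooth fibre is the bundle of $p$-forms.

\begin{theorem}[Steenbrink]\label{thm:steenbrink}
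Suppose that the components of $Y_0$ are K\"ahler. After shrinking $\Delta$, the numbers $h^q(Y_t,\Lambda^p)$ are independent of $t\in\Delta$, and the Fr\"olicher spectral sequence of $Y_t$ degenerates at $E_1$ for $t\neq0$.
\end{theorem}

Indeed, the construction of the limiting mixed Hodge structure needs only that the components be K\"ahler, and it gives
$$\sum_{p+q=m}h^q(Y_0,\Lambda^p)=b_m(Y_t);$$
see \cite{St} and \cite[Section 11.2]{PS}. Both statements then follow from semicontinuity and the Fr\"olicher inequality.

\section{Construction of the K\"ahler metrics}\label{sec:construction}

Throughout this section $\pi:Y\to\Delta$ is as in Theorem \ref{thm:semistable}, with $Y$ connected of dimension $n+1$. The proof has two steps. We first show that an almost closed Hermitian metric on $Y_t$ can be corrected to a K\"ahler metric. We then construct an almost closed metric.

\subsection{The geometry of the fibres}
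We take $t\neq0$ small and put $L=-\log|t|^2$. All constants are independent of $t$, and we write $A\lesssim B$ if $A\leq CL^NB$ for some constants $C$ and $N$.

Fix a smooth Hermitian metric on the dual of $\Lambda^1$. It restricts to a Hermitian metric $g$ on each $Y_t$, with respect to which norms are taken unless we say otherwise. Near a point of $Y_0$ there are coordinates in which $\pi=z_0\cdots z_r$, and there $g$ is uniformly equivalent to the flat metric
\begin{equation}\label{eq:flat}
\sum_{1\leq j\leq r}\frac{|dz_j|^2}{|z_j|^2}+\sum_{j>r}|dz_j|^2.
\end{equation}
In particular the volume of $Y_t$ is $O(L^n)$. The functions $\log z_1,\dots,\log z_r,z_{r+1},\dots,z_n$ give a chart of fixed radius around each point of $Y_t$, in which $g$ is uniformly positive and has bounded derivatives of all orders. Interior elliptic estimates on $Y_t$ therefore hold with uniform constants. Likewise, a smooth form on $Y$ restricts to forms on the $Y_t$ which are bounded in every $C^m$.

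\begin{definition}
A family of forms, defined on open subsets of the $Y_t$, is \emph{negligible} if its $C^m$ norm is $O(L^{-N})$ for all $m$ and $N$.
\end{definition}

\subsection{Solving the $\db$-equation}

\begin{proposition}\label{prop:dbar}
Let $q\in\{1,2\}$, and let $\eta$ be a smooth $\db$-exact $(p,q)$-form on $Y_t$. The solution of $\db\gamma=\eta$ of least $L^2$ norm satisfies
$$\|\gamma\|_{L^2}\lesssim\|\eta\|_{L^2},$$
with constants independent of $\eta$. If $\eta$ is negligible, then so is $\gamma$.
\end{proposition}

\begin{proof}
The second claim follows from the first by elliptic regularity, since the least solution satisfies $\db^*\gamma=0$. For the first, it is enough to find one $L^2$ solution obeying the estimate.

Cover $Y_0$ by finitely many polydiscs $V_j$ of radius less than one, each relatively compact in a chart of the kind above. Shrink $\Delta$ so that the Stein sets $U_j=V_j\cap\pi^{-1}(\Delta)$ cover $Y$. Choose smooth functions $\rho_j$, compactly supported in $U_j$, whose sum is one near $Y_0$. Let $(\mathsf C^\bullet,\delta)$ be the \v Cech complex of holomorphic sections of $\Lambda^p$ for this cover, and let $\mathsf Z^\bullet$ denote the cocycles. These are Fr\'echet spaces.

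\emph{Step 1: An estimate on the total space.} By Theorem \ref{thm:steenbrink} and Grauert's theorem, $H^k(Y,\Lambda^p)$ is a free $\O(\Delta)$-module of finite rank, and a basis restricts to a basis of $H^k(Y_t,\Lambda^p)$ for each $t$. Let $e_1,\dots,e_h$ be cocycles representing a basis. The map
\begin{equation}\label{eq:onto}
\O(\Delta)^h\oplus\mathsf C^{k-1}\to\mathsf Z^k,\qquad(\lambda,b)\mapsto\sum_l\lambda_le_l+\delta b
\end{equation}
is a continuous surjection of Fr\'echet spaces. By the open mapping theorem, convergent sequences lift through it to convergent sequences.

We claim that there is a constant $C$ with the following property for all small $t$. If $x\in\mathsf C^q$ has $L^2$ norm at most one, with respect to fixed smooth metrics, and $x|_{Y_t}$ is a coboundary, then $x=\delta b$ on $Y_t$ for some $b\in\mathsf C^{q-1}$ whose components are bounded by $C$ on the corresponding intersections of the supports of the $\rho_j$.

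If not, there are $t_\nu\to0$ and such cochains $x_\nu$ for which the best bound tends to infinity. Write $\delta x_\nu=(\pi-t_\nu)y_\nu$. The $x_\nu$ are locally bounded. So are the $y_\nu$, by the maximum principle on small discs whose boundaries avoid $Y_0$. Passing to a subsequence, we may assume that both sequences converge. Each $y_\nu$ is a cocycle whose class is killed by $\pi-t_\nu$, and hence is zero. Lifting through \eqref{eq:onto}, we find a convergent sequence $w_\nu$ with $\delta w_\nu=y_\nu$. Then $x_\nu-(\pi-t_\nu)w_\nu$ is a convergent sequence of cocycles, so
$$x_\nu-(\pi-t_\nu)w_\nu=\sum_l\lambda_{l,\nu}e_l+\delta b_\nu$$
with $b_\nu$ convergent. Restricting to $Y_{t_\nu}$ shows first that $\lambda_{l,\nu}(t_\nu)=0$, and then that $x_\nu=\delta b_\nu$ there. This contradiction proves the claim.

\emph{Step 2: Local estimates on the fibre.} Let $U$ be an intersection of some of the $U_j$, with the coordinates of one of them. On the Stein manifold $U\cap Y_t$ we have $|t|\leq|z_j|\leq1$ for $j\leq r$. Thus the function
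$$L^{-2}\sum_{1\leq j\leq r}(\log|z_j|)^2+\sum_{j>r}|z_j|^2$$
is uniformly bounded, and its Levi form is at least a fixed multiple of $L^{-2}$ times the flat metric \eqref{eq:flat}. We use it as the weight in H\"ormander's theorem \cite[Chapter VIII]{De}. It follows that a $\db$-closed $L^2$ form of type $(p,q')$ on $U\cap Y_t$, with $q'\geq1$, has a primitive whose $L^2$ norm is at most $CL$ times its own.

Next, the form
$$\Upsilon=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\dots\wedge dz_n$$
has $g$-norm comparable to one, and $d\pi\wedge\Upsilon=dz_0\wedge\dots\wedge dz_n$. The Ohsawa--Takegoshi theorem \cite{OT}, applied to the bounded function $\pi-t$ on $U$, therefore extends any holomorphic $L^2$ function on $U\cap Y_t$ to $U$, increasing its $L^2$ norm by at most a constant factor. The same holds for sections of $\Lambda^p$, which is trivial on the chart.

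\emph{Step 3: Conclusion.} Suppose that $q=2$. By Step 2 we can solve
$$\db\eta_j=\eta\ \text{ on }U_j\cap Y_t,\qquad\db\eta_{jk}=\eta_k-\eta_j\ \text{ on }U_j\cap U_k\cap Y_t,$$
with all norms $\lesssim\|\eta\|_{L^2}$. The holomorphic cocycle $\delta(\eta_{jk})$ represents the class of $\eta$ up to sign, so it is a coboundary by Leray's theorem. Extend it to an element of $\mathsf C^2$ by Step 2, and apply Step 1. We obtain a holomorphic cochain $b$, of size $\lesssim\|\eta\|_{L^2}$ on the supports of the $\rho_j$, such that $\eta_{jk}-b_{jk}$ is a cocycle on $Y_t$. Then
$$\gamma=\sum_j\rho_j\eta_j-\sum_{j,k}\rho_k\,\db\rho_j\wedge(\eta_{jk}-b_{jk})$$
is equal on $U_k\cap Y_t$ to $\eta_k-\db\sum_j\rho_j(\eta_{jk}-b_{jk})$. So $\db\gamma=\eta$, and $\gamma$ satisfies the required estimate.

For $q=1$ we apply the same argument to the holomorphic cocycle $\eta_k-\eta_j$, and take $\gamma=\sum_j\rho_j(\eta_j-b_j)$.
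\end{proof}

\subsection{Correcting an almost closed metric}

\begin{proposition}\label{prop:correct}
Suppose that the $Y_t$ carry Hermitian metrics $\omega$ such that $g\lesssim\omega\lesssim g$ and $d\omega$ is negligible. Then $Y_t$ is K\"ahler for all small $t\neq0$.
\end{proposition}

\begin{proof}
We use three consequences of the degeneration in Theorem \ref{thm:steenbrink}. On $Y_t$, the operator $\partial$ takes $\db$-closed forms to $\db$-exact forms, holomorphic forms are closed, and $d$-exact holomorphic forms vanish.

We first replace $\omega$ by a closed form. By Proposition \ref{prop:dbar}, there is a negligible $(1,1)$-form $\xi$ with $\db\xi=\db\omega$. Then $\partial(\omega-\xi)$ is negligible and $\db$-exact, so it equals $-\db\tau$ for a negligible $(2,0)$-form $\tau$. Now $d(\omega-\xi+\tau)=\partial\tau$ is a $d$-exact $(3,0)$-form, so it is holomorphic and hence zero. Thus $\Omega=\Rea(\omega-\xi+\tau)$ is a closed real form, and $\Omega-\omega$ is negligible. Replacing $\omega$ by $\Omega^{1,1}$, which satisfies the same hypotheses for small $t$, we may write
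$$\Omega=\bar\beta+\omega+\beta,$$
where $\beta$ is a negligible $\db$-closed $(0,2)$-form and $\partial\db\omega=0$.

We next represent the Dolbeault class of $\beta$ by a small antiholomorphic form. In this paragraph we use the $L^2$ norms defined by $\omega$, which agree with those defined by $g$ up to powers of $L$. Let $H$ be the space of $\db$-harmonic $(0,2)$-forms, and let $A$ be the space of conjugates of holomorphic two-forms. Since $\partial\db\omega=0$, Demailly's Hermitian version of the K\"ahler identities \cite[Chapter VII, \S1]{De} reads
$$\Delta_{\db}=[\partial+T,(\partial+T)^*]-[\partial\omega,(\partial\omega)^*],\qquad T=[\Lambda_\omega,\partial\omega],$$
where the brackets are graded commutators. For $\eta\in H$ this gives
$$\|\db\bar\eta\|=\|\partial\eta\|\leq C\sup|\partial\omega|_\omega\,\|\eta\|.$$
By Proposition \ref{prop:dbar} for $(2,1)$-forms, the distance from $\eta$ to $A$ is $\lesssim\|\db\bar\eta\|$. As $\partial\omega$ is negligible, this distance is at most $\frac12\|\eta\|$ for small $t$. So if $P_H$ and $P_A$ are the orthogonal projections, the operator $P_HP_A:H\to H$ has an inverse of norm at most two. Define a holomorphic two-form $\sigma$ by
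$$\bar\sigma=P_A(P_HP_A)^{-1}P_H\beta.$$
Then $\|\sigma\|\leq2\|\beta\|$, so $\sigma$ is negligible by the Cauchy estimates.

The form $\beta-\bar\sigma$ is $\db$-closed, because $\sigma$ is closed, and its harmonic part vanishes by construction. By Proposition \ref{prop:dbar} it equals $\db\gamma$ for a negligible $(0,1)$-form $\gamma$. Hence
$$\Omega-\sigma-\bar\sigma-d(\gamma+\bar\gamma)=\omega-\partial\gamma-\db\bar\gamma$$
is a closed real $(1,1)$-form. It is positive for small $t$, since $g\lesssim\omega$ and $\gamma$ is negligible.
\end{proof}

\subsection{The dual complex}
We write $D_{ab}=D_a\cap D_b$, and similarly for further intersections. These are compact K\"ahler manifolds, on each of which the $\kappa_a$ induce a single class $\kappa$. A \emph{constant cochain} is an alternating family of locally constant real functions on the intersections $D_{a_0\dots a_p}$. In other words, it is a real cochain of the dual complex of $Y_0$.

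Give the constant two-cochains the inner product
$$\langle\mu,\mu'\rangle=\sum_{a<b<c}\int_{D_{abc}}\mu_{abc}\,\mu'_{abc}\,\kappa^{n-2},$$
and let $\cH$ be the orthogonal complement of the coboundaries in the cocycles. If $n<2$ there are no triple intersections, and $\cH=0$.

\begin{lemma}\label{lem:index}
For $\mu\in\cH$, the $\R$-divisor $E_{ab}=\sum_{c\neq a,b}\mu_{abc}D_{abc}$ on $D_{ab}$ has zero cohomology class.
\end{lemma}

\begin{proof}
Pairing $\mu$ with the coboundary of a cochain supported on one component of $D_{ab}$ shows that $E_{ab}\cdot\kappa^{n-2}=0$ on that component. If $n=2$, this is the claim.

Suppose that $n\geq3$. The cocycle condition says that $\mu_{abd}+\mu_{bcd}+\mu_{cad}=\mu_{abc}$ on $D_{abcd}$. Hence on each component of $D_{abc}$ we have an equality of classes
$$E_{ab}+E_{bc}+E_{ca}=\mu_{abc}\sum_dc_1(\O_Y(D_d))=0,$$
where the sum is over all components of $Y_0$, and vanishes because $Y_0$ is a principal divisor. It follows that
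$$\sum_{a<b}\int_{D_{ab}}E_{ab}^2\,\kappa^{n-3}=\sum_{a<b<c}\int_{D_{abc}}\mu_{abc}(E_{ab}+E_{bc}+E_{ca})\,\kappa^{n-3}=0.$$
Each $E_{ab}$ is primitive. By the Hodge index theorem, every term on the left is therefore nonpositive, and is zero only if the class of $E_{ab}$ vanishes.
\end{proof}

\subsection{Gluing the metrics}
Let $s_a$ be the canonical section of $\O_Y(D_a)$. Choose Hermitian metrics on these line bundles so that the functions $\ell_a=\log|s_a|^2$ sum to $\log|\pi|^2$. On $Y_t$ put
$$x_a=-\ell_a/L,\qquad\text{so that}\qquad\sum_ax_a=1.$$
The $\ell_a$ are bounded above, and their derivatives of positive order are bounded with respect to $g$. So the $x_a$ are bounded in every $C^m$.

Let $M$ be the number of components of $Y_0$. The sets $W_a=\{x_a>1/(4M)\}$ cover $Y_t$. For a set of indices $I$, the intersection $W_I$ of the corresponding $W_a$ lies in any given neighbourhood of $D_I$ once $t$ is small. We will use the following observation.

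\begin{enumerate}
\item[$(**)$] A smooth form defined near $D_I$, whose pullback to $D_I$ is zero, is negligible on $W_I$.
\end{enumerate}

\noindent Indeed, such a form lies locally in the ideal generated by $z_a,\bar z_a,dz_a,d\bar z_a$ for $a\in I$, where $z_a$ is a coordinate defining $D_a$. On $W_a$ the function $z_a$ is $O(|t|^{1/(4M)})$ in every $C^m$.

Choose K\"ahler forms in the classes $\kappa_a$, and extend them to Hermitian metrics $\omega_a$ on $Y$. By $(**)$, the form $d\omega_a$ is negligible on $W_a$.

\begin{lemma}\label{lem:potentials}
There are real functions $F_{ab}=-F_{ba}$ on $W_{ab}$ such that
\begin{enumerate}[(i)]
\item $\omega_a-\omega_b-dd^cF_{ab}$ is negligible on $W_{ab}$;
\item $F_{ab}+F_{bc}+F_{ca}$ is negligible on $W_{abc}$;
\item $F_{ab}$ is a linear combination of $1$ and the $x_c$, with coefficients lying in a bounded subset of a fixed finite dimensional space of smooth functions on $Y$.
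\end{enumerate}
\end{lemma}

\begin{proof}
By the $\partial\db$-lemma on $D_{ab}$, there are smooth functions $f_{ab}=-f_{ba}$ on $Y$ such that $\omega_a-\omega_b-dd^cf_{ab}$ pulls back to zero on $D_{ab}$. The restriction of $f_{ab}+f_{bc}+f_{ca}$ to $D_{abc}$ is pluriharmonic, so these restrictions form a constant cocycle $m$. We must cancel $m$ without disturbing $(i)$.

Let $\mu\in\cH$. Extend each $\mu_{abc}$ to a smooth function on $Y$ which is locally constant near $D_{abc}$. Near $D_{ab}$ and away from the other components, $dd^c\sum_{c\neq a,b}\mu_{abc}\ell_c$ agrees with a smooth closed form. By the Poincar\'e--Lelong formula, the pullback of this form to $D_{ab}$ represents a multiple of the class of $E_{ab}$, which is zero by Lemma \ref{lem:index}. So there is a smooth function $v_{ab}$ on $Y$ such that, for
$$G_{ab}(\mu)=\sum_{c\neq a,b}\mu_{abc}\ell_c+v_{ab},$$
the smooth form $dd^cG_{ab}(\mu)$ pulls back to zero on $D_{ab}$. We make all of these choices alternating in the indices and linear in $\mu$.

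Near $D_{abc}$, consider the function
$$G_{ab}(\mu)+G_{bc}(\mu)+G_{ca}(\mu)-\mu_{abc}\log|\pi|^2.$$
Since $\mu$ is a cocycle and $\log|\pi|^2=\sum_d\ell_d$, all the logarithmic singularities cancel, and the function is smooth. Its restriction $p_{abc}(\mu)$ to $D_{abc}$ is pluriharmonic, hence locally constant. The formula shows that $p(\mu)$ is a cocycle, and it depends linearly on $\mu$.

Now let $u$ be a constant one-cochain, extended to $Y$ in the same way as $\mu$, and on $W_{ab}$ set
$$F_{ab}=f_{ab}+L^{-1}G_{ab}(\mu)-u_{ab}.$$
As long as $\mu$ and $u$ remain bounded as $t\to0$, property $(iii)$ is clear and $(i)$ follows from $(**)$. Since $\log|\pi|^2=-L$ on $Y_t$, it also follows from $(**)$ that the coboundary of $F$ is, up to negligible terms,
$$m-\big(\mu+\delta u-L^{-1}p(\mu)\big).$$
Restrict $u$ to a fixed complement of the one-cocycles. Then $(\mu,u)\mapsto\mu+\delta u$ is an isomorphism onto the finite dimensional space of constant two-cocycles. For large $L$ its perturbation by $L^{-1}p$ is again an isomorphism, with bounded inverse. We may therefore choose bounded $\mu$ and $u$, depending on $t$, for which the last displayed expression vanishes.
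\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semistable}]
Let $\vartheta\geq0$ be a smooth function on $\R$ which vanishes exactly on $(-\infty,1/(2M)]$. Some $x_a$ is at least $1/M$ at each point, so the functions $\chi_a=\vartheta(x_a)/\sum_b\vartheta(x_b)$ form a partition of unity subordinate to the $W_a$, which is bounded in every $C^m$. On $W_a$ define
$$\omega^{(a)}=\omega_a-dd^c\sum_b\chi_bF_{ab}.$$
On $W_{ac}$ we have
$$\omega^{(a)}-\omega^{(c)}=(\omega_a-\omega_c-dd^cF_{ac})-dd^c\sum_b\chi_b(F_{ab}+F_{bc}+F_{ca}),$$
which is negligible by Lemma \ref{lem:potentials}. Also $d\omega^{(a)}=d\omega_a$ is negligible. So for any constant $K$, the real $(1,1)$-form
$$\omega=\sum_a\chi_a\omega^{(a)}+K\,dd^c\sum_ax_a^2$$
has negligible exterior derivative, and satisfies $\omega\leq Cg$.

It remains to bound $\omega$ from below. Fix a Hermitian metric $h$ on $Y$ with $\omega_a\geq4h$ for all $a$, and put $\lambda=\sum_adx_a\wedge d^cx_a\geq0$. The form $h+\sum_a d\ell_a\wedge d^c\ell_a$ is positive definite on the logarithmic tangent bundle, so
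\begin{equation}\label{eq:lower}
h+L^2\lambda\geq C^{-1}g
\end{equation}
on $Y_t$. Since $dd^c\ell_a$ is the restriction of a smooth form on $Y$, we have $\pm dd^cx_a\leq CL^{-1}h$. Together with Lemma \ref{lem:potentials} $(iii)$, this gives
\begin{gather*}
d\chi_b\wedge d^c\chi_b\leq C\lambda,\qquad\pm dd^c\chi_b\leq C(\lambda+L^{-1}h),\\
|F_{ab}|\leq C,\qquad dF_{ab}\wedge d^cF_{ab}\leq C(h+\lambda).
\end{gather*}
By Lemma \ref{lem:potentials} $(i)$, the form $\omega^{(a)}$ differs by a negligible term from
$$\sum_b\chi_b\omega_b-\sum_b\big(d\chi_b\wedge d^cF_{ab}+dF_{ab}\wedge d^c\chi_b+F_{ab}\,dd^c\chi_b\big).$$
The first sum is at least $4h$. By the Cauchy--Schwarz inequality, the second is at most $h+C'\lambda$ for small $t$, where $C'$ is a constant independent of $K$. Finally,
$$dd^c\sum_ax_a^2\geq2\lambda-CL^{-1}h.$$
Taking $2K=C'+2$, we find that for small $t$ the form $\omega$ is at least $2(h+\lambda)$, up to a negligible error. By \eqref{eq:lower} it follows that $\omega\geq C^{-1}L^{-2}g$. Proposition \ref{prop:correct} now completes the proof.
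\end{proof}

\section{K\"ahler geometry of tamed families}\label{sec:general}

\subsection{Limits of K\"ahler fibres}
Theorem \ref{thm:semistable} produces K\"ahler fibres along any one arc through $0$, but only within a distance which depends on the arc. The following result lets us remove this dependence.

\begin{proposition}\label{prop:limit}
Let $Y\to\Delta$ be a tamed semistable family, and suppose that $Y_t$ is K\"ahler for a sequence of nonzero $t$ tending to $0$. Then every component of $Y_0$ is K\"ahler.
\end{proposition}

\begin{proof}
We may assume that the fibres have pure dimension $n\geq1$. Let $\Omega$ be a taming form near $Y_0$, and let $\omega=\Omega^{1,1}$. The restriction of $\Omega$ to any complex subspace of a tangent space is symplectic, and induces the complex orientation. Hence on any $n$-dimensional submanifold, the $(n-1,n-1)$-part of $\Omega^{n-1}$ is strictly positive.

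Let $X$ be a connected component of a K\"ahler fibre. By Lemma \ref{lem:class}, the class $\alpha=[\Omega|_X]^{1,1}$ is K\"ahler. We claim that it contains a current $T\geq\omega/n$, and for this we follow Chiose and Popovici \cite{Ch2,Po}. By Lamari's duality lemma \cite[Lemme 3.3]{La}, it is enough to show that
\begin{equation}\label{eq:lamari}
\int_X\alpha\wedge\Gamma\geq\frac1n\int_X\omega\wedge\Gamma
\end{equation}
for every strictly positive $\partial\db$-closed $(n-1,n-1)$-form $\Gamma$. Scale $\Gamma$ so that $\int_X\omega\wedge\Gamma=\alpha^n$. By Yau's theorem \cite{Yau}, there is a K\"ahler form $\kappa\in\alpha$ with $\kappa^n=\omega\wedge\Gamma$. The inequality $\omega\leq(\operatorname{tr}_\kappa\omega)\kappa$ gives
$$\frac{\kappa\wedge\Gamma}{\kappa^n}\cdot\frac{\omega\wedge\kappa^{n-1}}{\kappa^n}\geq\frac1n,$$
so by the Cauchy--Schwarz inequality
$$\int_X\kappa\wedge\Gamma\cdot\int_X\omega\wedge\kappa^{n-1}\geq\frac{(\alpha^n)^2}{n}.$$
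Since $\int_X\omega\wedge\kappa^{n-1}=[\Omega]\cdot\alpha^{n-1}=\alpha^n$, this is \eqref{eq:lamari}.

We next bound the mass of $T$. Write $[\Omega|_X]=\sigma+\alpha+\bar\sigma$, with $\sigma$ a holomorphic two-form. The numbers
$$N_k=\frac{n!}{k!\,k!\,(n-2k)!}\,\sigma^k\bar\sigma^k\alpha^{n-2k}$$
are nonnegative, and so
$$\int_XT\wedge\Omega^{n-1}=\sum_k\frac{n-2k}{n}N_k\leq\sum_kN_k=\int_X\Omega^n.$$
Summed over the components of $Y_t$, the right hand side is independent of $t$.

Let $D$ be a component of $Y_0$, and let $D^\circ\subset D$ be the complement of the other components. The family is a submersion along $D^\circ$. A horizontal distribution therefore identifies each relatively compact open subset of $D^\circ$ with an open subset of $Y_t$ for small $t$, and the complex structures converge smoothly. By the mass bound, a subsequence of our currents converges to a closed $(1,1)$-current $T_0\geq\omega/n$ on $D^\circ$ of finite mass. By the Skoda--El Mir theorem \cite[Chapter III, \S2]{De}, its extension by zero to $D$ is closed, and so is a K\"ahler current. Thus $D$ is in class $\cC$, and it is K\"ahler by Theorem \ref{thm:chiose}.
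\end{proof}

\begin{corollary}\label{cor:smooth}
If one fibre of a tamed proper submersion over a connected manifold is K\"ahler, then all of its fibres are.
\end{corollary}

\begin{proof}
Any two points of the base are joined by a chain of holomorphic discs, so we may assume that the base is a disc. The set of K\"ahler fibres is open by the Kodaira--Spencer theorem, and closed by Proposition \ref{prop:limit}.
\end{proof}

\subsection{Families over an arbitrary base}

\begin{proposition}\label{prop:generic}
Let $Z\to B$ be a surjective tamed proper map of irreducible complex spaces. If one fibre is in class $\cC$, then so is every fibre over the complement of some proper analytic subset of $B$.
\end{proposition}

\begin{proof}
Let $Z_0$ be the given fibre. We may assume that $\dim B>0$. Let $\tilde Z\to Z$ be a resolution of singularities which is projective locally over $B$. By the theorems of Remmert and Sard, there is a connected manifold $B^\circ\subset B$, the complement of a proper analytic subset, over which $\tilde Z\to B$ is a submersion. Choose a holomorphic map $\Delta\to B$ sending $0$ to $0$ and $\Delta^*$ into $B^\circ$.

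Apply Theorem \ref{thm:reduction} to the closure of $\tilde Z\times_B\Delta^*$ in $\tilde Z\times_B\Delta$. This gives a semistable family $Y\to\Delta$ whose fibres over $\Delta^*$ are fibres of $\tilde Z$ over $B^\circ$. By Lemma \ref{lem:stable}, there is a taming form $\Omega$ near $Y_0$. Each component $D_a$ of $Y_0$ has a projective morphism to $Z_0$, so it is in class $\cC$, and hence is K\"ahler by Theorem \ref{thm:chiose}. The classes $\kappa_a=[\Omega|_{D_a}]^{1,1}$ are K\"ahler by Lemma \ref{lem:class}. They agree on intersections, since restriction respects the Hodge decomposition.

By Theorem \ref{thm:semistable}, some fibre of $\tilde Z$ over $B^\circ$ is K\"ahler. By Corollary \ref{cor:smooth}, all of them are. For $s\in B^\circ$ the fibre $Z_s$ is the image of $\tilde Z_s$, so it is in class $\cC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tamed}]
Suppose that $X_0$ is in class $\cC$. We show by induction on dimension that for every closed analytic subset $Z\subset\X$, the fibres $Z_s$ are in class $\cC$ for all $s$ near $0$. Only finitely many irreducible components of $Z$ meet $X_0$, and the union of the others has closed image not containing $0$. So we may assume that $Z$ is irreducible and meets $X_0$.

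Proposition \ref{prop:generic} then gives a proper analytic subset $B'\subset\pi(Z)$ outside which the fibres of $Z$ are in class $\cC$. The remaining fibres are those of $Z\cap\pi^{-1}(B')$, which has smaller dimension than $Z$. This completes the induction, and proves openness.

Now suppose that $\pi$ is flat, and that $0$ is a limit of other points whose fibres are in class $\cC$. Some irreducible component $B$ of $S$ contains both $0$ and one of these points. Flat maps are open, and flatness is preserved by base change, so every irreducible component of $\pi^{-1}(B)$ maps onto $B$. There are finitely many such components, as each of them meets $X_0$. Applying Proposition \ref{prop:generic} to each, we find that $X_s$ is in class $\cC$ for $s$ outside a proper analytic subset of $B$.

After a base change we may therefore assume that $S$ is a disc, and that $X_s$ is in class $\cC$ for $s\neq0$. By flatness, Theorem \ref{thm:reduction} applies to $\X$, and gives a tamed semistable family $Y$ whose central fibre maps onto $X_0$. The other fibres of $Y$ are in class $\cC$, and hence are K\"ahler by Theorem \ref{thm:chiose}. By Proposition \ref{prop:limit} the components of $Y_0$ are K\"ahler, so $X_0$ is in class $\cC$.
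\end{proof}

\subsection{Singular fibres}
To treat fibres with rational singularities, we extend Chiose's theorem to them. Here $H^{1,1}_{BC}(X)$ denotes the space of classes of real $(1,1)$-forms with local potentials. We need two facts about a normal compact space $X$ in class $\cC$ with a resolution $f:Y\to X$. They are used only in the next proposition.

\begin{enumerate}[(a)]
\item If $X$ has rational singularities, then a real $(1,1)$-class on $Y$ which vanishes on every contracted curve is the pullback of a class in $H^{1,1}_{BC}(X)$ \cite[Lemma 3.3]{HP}.
\item A class $\alpha\in H^{1,1}_{BC}(X)$ is nef if $f^*\alpha$ is nef. A nef class is K\"ahler if $\alpha^{\dim V}\cdot V>0$ for every irreducible subvariety $V\subset X$ of positive dimension \cite[Section 2]{DHP}.
\end{enumerate}

\begin{proposition}\label{prop:rational}
Let $X$ be a normal compact space in class $\cC$ with rational singularities. If $X$ carries a taming form $\Omega$, then $X$ is K\"ahler.
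\end{proposition}

\begin{proof}
Let $V\subset X$ be an irreducible subvariety of positive dimension, and let $\nu:\tilde V\to V$ be a resolution obtained by blowing up. There is an effective divisor $E$ on $\tilde V$ such that $-E$ is relatively ample. As in Lemma \ref{lem:stable}, the class $[\nu^*\Omega]-\epsilon[E]$ contains a taming form for all small $\epsilon>0$. So $\tilde V$ is K\"ahler by Theorem \ref{thm:chiose}. Put $\alpha_V=[\nu^*\Omega]^{1,1}$. By Lemma \ref{lem:class} the classes $\alpha_V-\epsilon[E]$ are K\"ahler. Thus $\alpha_V$ is nef and big, and in particular has positive top self-intersection.

We may assume that $X$ is irreducible, and we write $f:Y\to X$ for the resolution in the case $V=X$. The class $\alpha_X$ vanishes on contracted curves, since $f^*\Omega$ does. By (a), it equals $f^*\alpha$ for some $\alpha\in H^{1,1}_{BC}(X)$.

For general $V$, choose a compact K\"ahler manifold $W$ mapping onto a component of $\tilde V\times_XY$ which dominates $\tilde V$. Both $\nu^*\alpha$ and $\alpha_V$ pull back on $W$ to the $(1,1)$-component of the class of the pullback of $\Omega$. Pullback by a surjection of compact K\"ahler manifolds is injective on cohomology, so $\nu^*\alpha=\alpha_V$. Hence $\alpha^{\dim V}\cdot V>0$, and $\alpha$ is a K\"ahler class by (b).
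\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Lemma \ref{lem:extend} and properness, we may shrink $S$ so that $\X$ carries a taming form. A compact K\"ahler space is in class $\cC$, so $(i)$ follows from Theorem \ref{thm:tamed}. Every fibre carries a taming form, so $(ii)$ follows from $(i)$, by Theorem \ref{thm:chiose} for smooth fibres and by Proposition \ref{prop:rational} for fibres with rational singularities.
\end{proof}

We finish with an example, of a well known type, which shows that some restriction on the singularities is needed in Theorem \ref{mainthm} $(ii)$.

\begin{example}\label{example}
Let $N$ be the nodal cubic obtained from $\pr^1$ by identifying $0$ with $\infty$, with its natural $\C^*$-action. For $\zeta\in\C^*$, let $X_\zeta$ be obtained from $\pr^1\times N$ by identifying $(0,w)$ with $(\infty,\zeta w)$. These surfaces form a locally trivial family, and $X_1=N\times N$ is projective.

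Suppose that $X_\zeta$ has a K\"ahler metric, and let $\omega$ be its pullback to the normalisation $\pr^1\times\pr^1$. Consider the function
$$I(z)=\int_{\{z\}\times\pr^1}\log|w|^2\,\omega$$
on $\pr^1$. By the Poincar\'e--Lelong formula, $dd^cI$ is a multiple of the difference between the restrictions of $\omega$ to $\{w=0\}$ and $\{w=\infty\}$. These curves are identified in $X_\zeta$, so $I$ is constant. On the other hand, the second identification gives
$$I(\infty)=I(0)+\log|\zeta|^2\int_{\{0\}\times\pr^1}\omega.$$
Thus $X_\zeta$ is not K\"ahler when $|\zeta|\neq1$, although it is in class $\cC$, as Theorem \ref{mainthm} requires for $\zeta$ near $1$.
\end{example}

\end{document}
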